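\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{conj}{Conjecture}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Res}{\mathrm{Res}}
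\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\ini}{\mathrm{in}}
\numberwithin{equation}{section}

\title{Osculating lines and K-stability of Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the expected vanishing order of a valuation on a Fano complete intersection by the Chow forms of its varieties of osculating lines. We deduce that every smooth Fano complete intersection of dimension $n$, index at least $(\frac12+\varepsilon)(n+1)$ and average degree at least $C(\varepsilon)\log n$ is uniformly K-stable, whatever its codimension.
\end{abstract}

\maketitle

\section{Introduction}

A Fano manifold carries a K\"ahler--Einstein metric exactly when it is K-polystable \cite{CDS,Tian}. In examples, one usually verifies this by showing that the stability threshold is larger than one. If $-K_X=rH$, this means that the ratio of the log discrepancy $A(v)$ to the expected vanishing order $S(v)=S(H;v)$ is bounded below by a number larger than $r$, uniformly in the divisorial valuation $v$. Abban and Zhuang \cite{AZ22,AZ23} estimate this ratio by adjunction and by Seshadri constants, which works well when the index $r$ is small compared with the dimension $n$. When $r$ is comparable with $n$, an estimate can no longer afford to lose a large constant factor, and one has to control the difference $(n+1)S(v)-A(v)$.

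Our first result does this for complete intersections. For $x\in X$ and $k\ge 2$, consider the lines that have contact of order greater than $k$ with $X$ at $x$. As $x$ moves, the Chow forms of these varieties of lines form a twisted tensor field on $X$. Let $\rho_k(v)$ be its normalized order of vanishing along $v$, measured on logarithmic vector fields (Definition \ref{defn:rho}).

\begin{mthm}[Theorem \ref{thm:chow}]\label{main-1}
Let $X$ be a smooth Fano complete intersection of dimension $n\ge 2$. Then every divisorial valuation $v$ on $X$ satisfies
\[
(n+1)S(v)\le A(v)+\sum_{k\ge 2}\frac{\rho_k(v)}{k(k-1)}.
\]
\end{mthm}

The right hand side involves no volumes, and it is computed locally from the equations of $X$. We apply it to the following folklore conjecture; see \cite[Conjectures 1.1 and 1.2]{CDG} and \cite[Problem 6]{XZ}.

\begin{conj}
Every smooth Fano complete intersection in projective space, other than a linear space or a quadric, is K-stable.
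\end{conj}

Campo, DeVleming and Duarte Guerreiro \cite{CDG} proved this for the general member of each family. For arbitrary smooth hypersurfaces of degree $d$, it holds if $r\le 2$ \cite{Fuj,AZ22}, if $n\ge r^3$ \cite{AZ23}, and if $d\le 4$ or $n\le 2d$ (see \cite{LX} and the references there). In codimension $c\ge 2$, the literature covers intersections of two quadrics \cite{AGP}, threefolds \cite{AZ23}, and index one when $n\ge 10c$ \cite{Zhu} or when $X$ is a hypersurface in a quadric \cite{Hu}. Our main theorem concerns large index, and the codimension is allowed to grow with the dimension.

\begin{mthm}[Theorem \ref{thm:ci}]\label{main-2}
For every $\varepsilon>0$ there is a constant $C$ with the following property. Let $X\subseteq\bP^{n+c}$ be a smooth complete intersection of degrees $d_1,\dots,d_c\ge 2$. Put $e=\sum(d_i-1)$, so that the index is $r=n+1-e$. If
\[
r\ge\left(\frac12+\varepsilon\right)(n+1)\qquad\text{and}\qquad \frac{e}{c}\ge C\log\frac{n+1}{e},
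\]
then
\[
\delta(X)\ge 1+\frac{e^2}{100\,r\,(n+1)}.
\]
In particular, $X$ is uniformly K-stable and has a K\"ahler--Einstein metric.
\end{mthm}

No generality is assumed, and only the average of the degrees has to be large. If the index also satisfies $r\le(1-\varepsilon)(n+1)$, the second hypothesis holds as soon as the average degree exceeds a constant depending on $\varepsilon$. The codimension may then be a fixed fraction of the dimension. The lower bound for $\delta(X)-1$ cannot be improved by more than a constant factor (Remark \ref{rem:sharp}).

Theorem \ref{main-2} does not settle the conjecture. It says nothing when $r\le\frac12(n+1)$, or when the degrees are small, as for intersections of quadrics and cubics. We have not tried to optimize $C$.

The proof has three steps. On a general linear section $Y$ of $X$, the osculating lines of low order behave well at every point. Theorem \ref{main-1} then shows that $(\dim Y+1)S-A$ can be large only for valuations on $Y$ that have many unusually large weights. Next, a destabilizing valuation on $X$ degenerates to such a valuation on $Y$. Finally, a B\'ezout type inequality limits the total size of the large weights. We compare these estimates for all possible codimensions of $Y$, and the harmonic sum that results is the source of the logarithm.

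Several ingredients come from earlier work. General linear sections are central in \cite{AZ22,AZ23}. The forms used to prove Theorem \ref{main-1} are Pukhlikov's hypertangent divisors \cite{Puk}, taken at the generic point, and the link between determinants and resultants is in the spirit of \cite{DR}. Our successive minima are modelled on those of Zhang \cite{Zha}. The dimension count in Lemma \ref{lem:birch} goes back to Birch \cite{Bir}, and the threshold $\frac12$ also appears in the study of lines by Beheshti and Riedl \cite{BR}. Estimating thresholds through initial ideals is the method of \cite{dFEM,DP}.

\subsection{Structure of the paper}
Section \ref{sec:pre} introduces the invariants of a valuation that we need and proves the B\'ezout type inequality. Theorem \ref{main-1} is proved in Section \ref{sec:chow} and applied to general linear sections in Section \ref{sec:sections}. Section \ref{sec:ci} contains the degeneration argument and the proof of Theorem \ref{main-2}.

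\section{Preliminary}\label{sec:pre}

\subsection{Notation and conventions}
The ground field is $\bC$. Throughout, $X\subseteq\bP^{N-1}$ is a smooth Fano complete intersection of dimension $n\ge2$, defined by forms $f_1,\dots,f_c$ of degrees $d_i\ge2$, and $H$ is the hyperplane class. We write
\[
m=n+1=N-c,\qquad e=\sum(d_i-1),\qquad r=m-e,\qquad D=\prod d_i .
\]
Let $R=\bigoplus R_t$ be the homogeneous coordinate ring and $\hX\subseteq\bC^N$ the affine cone. Since $R$ is Cohen--Macaulay, it is free of rank $D\prod\deg s_j$ over $\bC[s_1,\dots,s_m]$ for any homogeneous system of parameters $s_1,\dots,s_m$.

A \emph{valuation on $X$} is a nonnegative multiple of $\ord_E$, where $E$ is a prime divisor over $X$. The trivial valuation is allowed. Its log discrepancy is $A(v)$. For $s\in R_t$ we put $v(s)=v(s/x_0^t)$, where $x_0$ is a linear form that does not vanish on the center of $v$. All our invariants are homogeneous of degree one in $v$, so in proofs we may take $v=\ord_E$. We write $a_+=\max\{a,0\}$.

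\subsection{K-stability and stability thresholds}
Let $S_t(v)$ be the average of $v(s)/t$ over a basis of $R_t$ compatible with the filtration by $v$, and let $S(v)=\lim S_t(v)$. The average over any other basis is at most $S_t(v)$. Set
\[
\delta(H)=\inf_{v\neq0}\frac{A(v)}{S(v)},\qquad \delta(X)=\frac{\delta(H)}{r}.
\]
By \cite{FO,BJ}, $X$ is uniformly K-stable if and only if $\delta(X)>1$.

The numbers $S_t$ and $S$ are defined in the same way for any nonnegative linearly bounded multiplicative filtration of the section ring of a normal polarized variety. We will use \cite[Corollary 2.10]{BJ}: given the variety and $\iota>0$, there is $t_0$ such that $S_t\le(1+\iota)S$ for all $t\ge t_0$ and all such filtrations.

\subsection{Successive minima}
\begin{defn}
For $1\le j\le m$, let $\mu_j(v)$ be the supremum of those $\mu$ for which the forms $s$ of positive degree with $v(s)\ge\mu\deg s$ have a common zero locus of dimension less than $j$ in $\hX$.
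\end{defn}

Thus $0=\mu_1(v)\le\dots\le\mu_m(v)<\infty$.

\begin{lem}\label{lem:minima}
For every $\iota>0$ there is a homogeneous system of parameters $s_1,\dots,s_m$ of $R$ with $v(s_j)\ge(\mu_j(v)-\iota)\deg s_j$. Moreover, $\sum_j\mu_j(v)\le mS(v)$.
\end{lem}

\begin{proof}
Choose $s_m,s_{m-1},\dots$ in this order. Finitely many forms with $v(s)\ge(\mu_j-\iota)\deg s$ cut out a set of dimension less than $j$. Raise them to a common degree and let $s_j$ be a general linear combination. It vanishes on no component of the $j$-dimensional set $\{s_{j+1}=\dots=s_m=0\}$.

Let $\{b\}$ be a homogeneous basis of $R$ over $\bC[s_1,\dots,s_m]$. On the basis $\{s^\alpha b\}$ of $R_t$, the average of $\alpha_j\deg s_j$ is $t/m+o(t)$. Hence $mS(v)\ge\sum(\mu_j-\iota)$.
\end{proof}

\subsection{Weights and Taylor expansions}\label{sec:taylor}
Let $v=\ord_E$. Let $K=\bC(X)$, let $\cO\subseteq K$ be the valuation ring of $v$, and let $\pi$ be a uniformizer. Fix a linear form $x_0$ with $v(x_0)=0$. The coordinates of $\bC^N$ divided by $x_0$ give a tautological point $p\in\hX(\cO)$ with $x_0(p)=1$. As $X$ is smooth,
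\[
T_0=\{\xi\in\cO^N\mid x_0(\xi)=df_1(p)\xi=\dots=df_c(p)\xi=0\}
\]
is a direct summand of $\cO^N$ of rank $n$. It is the pullback of $T_X$.

In \'etale coordinates at the generic point of $E$ we find a commuting $\cO$-basis $\partial_1,\dots,\partial_n$ of the vector fields tangent to $E$. These satisfy $v(\partial_ah)\ge v(h)$ for $h\in K$. The vectors $\tau_a=\partial_ap$ span a lattice $T_v\subseteq T_0$.

\begin{defn}
The \emph{weights} $a_1(v)\ge\dots\ge a_n(v)\ge0$ of $v$ are defined by $T_0/T_v\cong\bigoplus\cO/\pi^{a_i}$.
\end{defn}

Taking determinants gives $\sum a_i(v)=A(v)$.

Let $R_K=R\otimes_\bC K$. For $s\in R_t$ consider the Taylor series
\[
\Theta(s)=\exp(\zeta_1\partial_1+\dots+\zeta_n\partial_n)(s/x_0^t)\in K[[\zeta_1,\dots,\zeta_n]].
\]
Extended $K$-linearly, $\Theta$ is a ring homomorphism on $R_K$. It is a formal parametrization $x=p+\sum\zeta_a\tau_a+\cdots$ of $X_K$ at $p$. After a change of the variables $\zeta$ by $\mathrm{GL}_n(\cO)$, we may take $\tau_1,\dots,\tau_n$ to be any basis of $T_v$. If $0\neq F\in R_{K,t}$ and the lowest homogeneous part $\Theta(F)_j$ has degree $j$, put
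\[
\ini(F)=x_0^{t-j}\,\Theta(F)_j\in K[x_0^{\pm1},\zeta].
\]

We use three extensions of $v$. Let $\{s_i\}$ be a homogeneous basis of $R$ compatible with $v$. On $R_K$ put
\[
v_K\Big(\sum c_is_i\Big)=\min\{v(c_i)+v(s_i)\},\qquad v_0\Big(\sum c_is_i\Big)=\min v(c_i).
\]
On $K[x_0^{\pm1},\zeta]$ let $v_\zeta$ be the minimum of $v$ on the coefficients. All three are valuations, because their associated graded rings are tensor products of domains over $\bC$. Each comes with an orthogonal basis, so it extends to exterior powers by declaring the wedge products of basis vectors orthogonal.

\begin{lem}\label{lem:minor}
If $F_1,\dots,F_k\in R_{K,t}$ have linearly independent initial forms, then
\[
v_K(F_1\wedge\dots\wedge F_k)\le v_\zeta(\ini F_1\wedge\dots\wedge\ini F_k).
\]
\end{lem}

\begin{proof}
Every coefficient of $\Theta(F)$ has valuation at least $v_K(F)$. So every maximal minor of the matrix of Taylor coefficients of the $F_i$ has valuation at least the left hand side. By block triangularity, every nonzero coefficient of $\bigwedge\ini F_i$ is such a minor.
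\end{proof}

This gives the B\'ezout type inequality between weights and successive minima.

\begin{lem}\label{lem:bezout}
For every $\lambda>0$ we have
\[
\prod_{j=1}^m(\lambda+\mu_j(v))\le D\,\lambda\prod_{i=1}^n(\lambda+a_i(v)).
\]
\end{lem}

\begin{proof}
Choose the $\tau_i$ so that the $\pi^{-a_i}\tau_i$ form a basis of $T_0$. There are linear forms $y_i\in R_1\otimes\cO$ with $\ini(y_i)=\pi^{a_i}\zeta_i$. Let $\beta_{t,1}\le\beta_{t,2}\le\cdots$ be the values of $v$ on a compatible basis of $R_t$. Any $k$ of the forms $x_0^{t-|\alpha|}y^\alpha$ lie in $R_t\otimes\cO$, so their wedge product has $v_K\ge\beta_{t,1}+\dots+\beta_{t,k}$. By Lemma \ref{lem:minor}, this sum is at most the sum of the corresponding $k$ numbers $\alpha\cdot a$. This is a weak majorization, and for $\theta>0$ it implies
\[
\sum_i\exp(-\theta\beta_{t,i})\ge\sum_{|\alpha|\le t}\exp(-\theta\,\alpha\cdot a).
\]
The left side does not decrease if the $\beta_{t,i}$ are replaced by the values of $v$ on another basis. Use the basis $\{s^\alpha b\}$ from Lemma \ref{lem:minima} with $\iota<\lambda$, multiply by $\exp(-\theta\lambda t)$, and sum over $t$. With $a_0=0$ we get
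\[
D\prod_{j=1}^m\frac{\deg s_j}{1-\exp(-\theta(\lambda+\mu_j-\iota)\deg s_j)}\ge\prod_{i=0}^n\frac1{1-\exp(-\theta(\lambda+a_i))}.
\]
Multiply by $\theta^m$, let $\theta\to0$, and then let $\iota\to0$.
\end{proof}

We only need a piecewise linear consequence. Put
\[
B_\lambda(v)=\sum_{j=1}^m(\lambda-\mu_j(v))_+,\qquad M_\lambda(v)=\sum_{i=1}^n(a_i(v)-2\lambda)_+ .
\]

\begin{cor}\label{cor:bezout}
For every $\lambda>0$ we have
\[
m\lambda-A(v)+\tfrac13M_\lambda(v)\le 2B_\lambda(v)+2\lambda\log D.
\]
\end{cor}

\begin{proof}
Take logarithms in Lemma \ref{lem:bezout} and use that for $x\ge0$,
\[
-\frac{(\lambda-x)_+}{\lambda}\le\log\frac{\lambda+x}{2\lambda}\le\frac{x-\lambda}{2\lambda}-\frac{(x-2\lambda)_+}{6\lambda}.\qedhere
\]
\end{proof}

\subsection{Resultants and osculating lines}\label{sec:res}
We use the following standard properties of the resultant of forms $h_1,\dots,h_i$ of degrees $l_1,\dots,l_i$ in variables $\zeta_1,\dots,\zeta_i$; see \cite{Jou}. Write $\Pi=\prod l_j$. The resultant has degree $\Pi/l_j$ in $h_j$, and it is unchanged when a multiple of one form is added to another. A linear substitution $\phi$ multiplies it by $(\det\phi)^\Pi$. Also
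\begin{equation}\label{eq:restrict}
\Res(h_1,\dots,h_{i-1},\zeta_i^l)=\Res(h_1|_{\zeta_i=0},\dots,h_{i-1}|_{\zeta_i=0})^l,
\end{equation}
where the empty resultant is $1$. If $\Res(h_1,\dots,h_i)\neq0$ and $\deg h=l_i$, then by Poisson's formula the norm of $h$ in $K[\zeta]/(h_1,\dots,h_{i-1},h_i-1)$ is
\begin{equation}\label{eq:poisson}
\pm\big(\Res(h_1,\dots,h_{i-1},h)/\Res(h_1,\dots,h_i)\big)^{l_i}.
\end{equation}

Now expand the equations of $X$ as
\[
f_i(x+\xi)=\sum_{l=0}^{d_i}g_{i,l}(x,\xi),
\]
where $g_{i,l}$ has degree $l$ in $\xi$. For $0\ne x\in\hX$, the tangent space $T_x\hX$ is cut out by the $g_{i,1}(x,\cdot)$. The spaces $\cT_x=T_x\hX/\bC x$ form the vector bundle $\cT=T_X(-1)$. We have $\det\cT^*=\cO_X(e-1)$, and $\cT^*(1)=\Omega_X(2)$ is globally generated.

Fix $k\ge2$ and consider the forms $g_{i,l}$ with $2\le l\le\min\{k,d_i\}$. They define the lines with contact of order greater than $k$. Let $e_k$ be their number and $\Pi_k$ the product of their degrees in $\xi$. Thus $e_k\le\min\{e,(k-1)c\}$. For $\xi_1,\dots,\xi_{e_k}\in T_x\hX$, let $\Ch_k(x;\xi_1,\dots,\xi_{e_k})$ be the resultant of the forms $g_{i,l}(x,\sum\zeta_a\xi_a)$.

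Adding a multiple of $x$ to some $\xi_a$ changes each of these forms by multiples of those of lower degree, so it does not change the resultant. Hence
\[
\Ch_k\in H^0\big(X,(\mathrm{Sym}^{\Pi_k}\cT^*)^{\otimes e_k}\otimes\cO_X(\Pi_kb_k)\big),\qquad b_k=\sum_{i,l}\frac{d_i-l}{l}\le e\log k .
\]
This section is not zero. Indeed, the lines on $X$ through a general point are free \cite[II.3.11]{Kol}. They therefore form a family of dimension $r-2$ (empty if $r=1$), and all the $g_{i,l}$ with $l\ge2$ form a regular sequence on the tangent space there.

\begin{defn}\label{defn:rho}
In the notation of Section \ref{sec:taylor}, put
\[
\rho_k(v)=\frac1{\Pi_k}\min\{v(\Ch_k(p;\xi_1,\dots,\xi_{e_k}))\mid\xi_1,\dots,\xi_{e_k}\in T_v\}.
\]
\end{defn}

This number is finite and nonnegative, and it does not depend on $k$ for $k\ge\max d_i$. Since the residue field is infinite, the minimum is attained for general $\xi_a$.

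\section{Chow forms and stability thresholds}\label{sec:chow}

The goal of this section is the following estimate.

\begin{thm}\label{thm:chow}
Every valuation $v$ on $X$ satisfies
\[
mS(v)\le A(v)+\sum_{k\ge2}\frac{\rho_k(v)}{k(k-1)}.
\]
\end{thm}

The number $S(v)$ compares $v_K$ with $v_0$ on $\det R_{K,t}$. We will evaluate both on a basis made of monomials in hypertangent forms at $p$. For $v_0$ the answer is a resultant. For $v_K$ we pass to initial forms and turn them into monomials one at a time. We first set up the bookkeeping.

Let $(\cR,u)$ be one of $(R_K,v_K)$, $(R_K,v_0)$ and $(K[x_0^{\pm1},\zeta],v_\zeta)$, where $x_0$ and the $\zeta_a$ have degree one. A \emph{system} is a tuple $\sigma=(x_0,\sigma_1,\dots,\sigma_n)$ of algebraically independent homogeneous elements of $\cR$ of positive degree. Its \emph{rank} is $[\mathrm{Frac}\,\cR:K(\sigma)]$. Choose a basis $\{b\}$ of this field extension consisting of homogeneous elements of $\cR$, and let $\cB_t$ be the set of products $\sigma^\alpha b$ of degree $t$. Since $\deg x_0=1$, the ratio $|\cB_t|/t^n$ has a positive limit, which does not depend on the basis. Define
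\[
\Phi(u,\sigma)=\limsup_{t\to\infty}\frac{m}{t\,|\cB_t|}\;u\Big(\bigwedge_{F\in\cB_t}F\Big)\in(-\infty,\infty].
\]

\begin{lem}\label{lem:independent}
The number $\Phi(u,\sigma)$ does not depend on the basis $\{b\}$.
\end{lem}

\begin{proof}
Let $\cM$ and $\cM'$ be the free $K[\sigma]$-modules generated by two bases. For $F\in\cM$, let $w(F)$ be the minimum of $v$ on its coefficients in the basis $\{\sigma^\alpha b\}$, and define $w'$ on $\cM'$ likewise. Choose nonzero homogeneous $h,h'\in K[\sigma]$ with $h\cM\subseteq\cM'$ and $h'\cM'\subseteq\cM$. By Gauss's lemma,
\[
w'(hF)\le w(h'hF)+O(1)=w(F)+O(1),\qquad u(hF)=u(F)+O(1).
\]
For a finite dimensional subspace $V\subseteq\cM'$, let $\Delta(V)$ be the value of $u-w'$ on $\det V$. The displayed estimates give $\Delta(h\cM_t)\ge u(\bigwedge\cB_t)-O(t^n)$.

Put $t'=t+\deg h$. The subspace $h\cM_t\subseteq\cM'_{t'}$ has codimension $o(t^n)$. A $w'$-orthonormal basis of it can be completed to one of $\cM'_{t'}$ by elements of $\cB'_{t'}$, each of which has $u\ge-O(t)$. Therefore
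\[
u\big({\textstyle\bigwedge}\cB'_{t'}\big)=\Delta(\cM'_{t'})\ge u\big({\textstyle\bigwedge}\cB_t\big)-o(t^{n+1}).
\]
The lemma follows by symmetry.
\end{proof}

The next two lemmas describe the two operations that we perform on systems.

\begin{lem}\label{lem:exchange}
Let $\sigma$ be a system, and let $\sigma'$ be obtained by replacing $\sigma_j$ with an element $\sigma'_j$ of the same degree $k$. Let $P\in K[\sigma][Y]$ be a monic polynomial of degree $\nu$ that is a power of the minimal polynomial of $\sigma_j'$. Assume that the coefficient $\gamma$ of $\sigma_j^\nu$ in $P(0)$ is nonzero. Then $\sigma'$ is a system, and
\[
\Phi(u,\sigma')=\Phi(u,\sigma)+\frac{v(\gamma)}{k\nu}.
\]
\end{lem}

\begin{proof}
We may assume that $P$ is the minimal polynomial. It is homogeneous, so $\gamma^{-1}P$ is monic of degree $\nu$ in $\sigma_j$. Thus the ring $Q=K[\sigma,\sigma'_j]$ is free over $K[\sigma]$ on the first $\nu$ powers of $\sigma_j'$, and free over $K[\sigma']$ on the first $\nu$ powers of $\sigma_j$. Let $\cM\subseteq\cR$ be a free graded $Q$-module of maximal rank. By Lemma \ref{lem:independent}, we may compute both sides with the two resulting bases of $\cM_t$.

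Filter $\cM$ by the powers of the ideal generated by the entries of $\sigma$ other than $\sigma_j$. The change of basis is then block triangular. If $\bar P$ is the reduction of $P$ modulo this ideal, the diagonal blocks are the changes of basis in the graded pieces of $K[\sigma_j,\sigma_j']/(\bar P)$. On polynomials of degree $a\ge\nu-1$, the change is multiplication by $(\sigma_j'/\sigma_j)^{a-\nu+1}$. It has size $\nu$ and determinant $\pm\gamma^{a-\nu+1}$. For smaller $a$ the two bases agree. So each basis element contributes $(a+O(1))v(\gamma)/\nu$, and the average of $a$ is $t/(mk)+o(t)$.
\end{proof}

\begin{lem}\label{lem:initial}
Let $\ini$ denote either the initial form on $(R_K,v_K)$, or the part of lowest degree in one variable $\zeta_i$ on $(K[x_0^{\pm1},\zeta],v_\zeta)$. If $\sigma$ and $\ini(\sigma)$ are systems of the same rank, then $\Phi(u,\sigma)\le\Phi(v_\zeta,\ini(\sigma))$.
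\end{lem}

\begin{proof}
For $\ini(\sigma)$ choose a basis consisting of monomials in $\zeta$, and write these as $\ini(b)$ with $b\in\cR$ homogeneous. The elements $\sigma^\alpha b$ have linearly independent initial forms, so they are linearly independent. As the ranks agree, $\{b\}$ is a basis for $\sigma$. Now apply Lemma \ref{lem:minor}, whose proof covers the second case as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chow}]
Let $\tau_1,\dots,\tau_n$ be a general basis of $T_v$. List the forms $g_{i,l}(p,\sum\zeta_a\tau_a)$ with $2\le l\le d_i$ as $g_1,\dots,g_e$, in order of nondecreasing degrees $l_1\le\dots\le l_e$. Let $g_j^{(i)}$ be obtained from $g_j$ by setting $\zeta_{i+1}=\dots=\zeta_n=0$, and put
\[
\varrho_i=\frac{v(\Res(g_1^{(i)},\dots,g_i^{(i)}))}{l_1\cdots l_i},\qquad\varrho_0=0 .
\]
As the basis is general, every $\varrho_i$ is finite and $\varrho_{e_k}=\rho_k(v)$. Write $\Pi=l_1\cdots l_e=\prod d_i!$.

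\emph{Step 1: the hypertangent system.} If $g_j$ comes from $g_{i,l}$, set
\[
z_j=-\sum_{k=1}^{l-1}x_0^{l-1-k}g_{i,k}(p,x-x_0p)\in R_{K,l-1}.
\]
Since $f_i(x)=\sum_{k=1}^{d_i}x_0^{d_i-k}g_{i,k}(p,x-x_0p)$ vanishes on $X$, we have $\ini(z_j)=g_j/x_0$.

Choose $\eta_1,\dots,\eta_c\in\cO^N$ with $x_0(\eta_j)=0$ and $df_i(p)\eta_j=\delta_{ij}$. The basis $p,\eta_1,\dots,\eta_c,\tau_1,\dots,\tau_n$ of $K^N$ has determinant of valuation $A(v)$. Its dual basis consists of $x_0$, the $g_{i,1}(p,\cdot)$, and linear forms $y_1,\dots,y_n$ with $\ini(y_a)=\zeta_a$. Let
\[
\sigma=(x_0,z_1,\dots,z_e,y_{e+1},\dots,y_n).
\]
On the hyperplane $x_0=0$, the $f_i$ and the $z_j$ restrict to the forms $\pm g_{i,l}(p,\cdot)$ with $1\le l\le d_i$. So in the dual basis, the resultant of the $N$ forms $f,\sigma$ is $\pm\Res(g_1^{(e)},\dots,g_e^{(e)})$. In particular, $\sigma$ is a system of parameters of $R_K$. Its rank is $D\prod(l_j-1)=\Pi$, and in the original coordinates
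\[
v(\Res(f,\sigma))=\Pi\cdot(\varrho_e-A(v)).
\]
Since $R_K$ is free over $K[\sigma]$, we may take $\cB_t$ to be a basis of $R_{K,t}$. On $\det R_{K,t}$, the difference $v_K-v_0$ equals $t\dim R_t\cdot S_t(v)$. Hence
\begin{equation}\label{eq:step1}
\Phi(v_K,\sigma)=\Phi(v_0,\sigma)+mS(v).
\end{equation}

\emph{Step 2: the value for $v_0$.} Replace the entries of $\sigma$ other than $x_0$, one at a time, by general forms of the same degrees with complex coefficients. All intermediate tuples are systems of parameters. At each step, apply Lemma \ref{lem:exchange} to the characteristic polynomial of the new entry on the free module $R_K$. By \eqref{eq:poisson}, the number $\Phi(v_0,\cdot)$ changes by the same amount as $v(\Res(f,\cdot))/\Pi$. Both vanish for the last system. Thus
\begin{equation}\label{eq:step2}
\Phi(v_0,\sigma)=\varrho_e-A(v).
\end{equation}

\emph{Step 3: the bound for $v_K$.} For $0\le i\le e$ let
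\[
\sigma^{(i)}=\Big(x_0,\frac{g_1^{(i)}}{x_0},\dots,\frac{g_i^{(i)}}{x_0},\frac{\zeta_{i+1}^{l_{i+1}}}{x_0},\dots,\frac{\zeta_e^{l_e}}{x_0},\zeta_{e+1},\dots,\zeta_n\Big).
\]
For $i\ge1$, let $\tilde\sigma^{(i)}$ be obtained by replacing $g_i^{(i)}$ with $\zeta_i^{l_i}$. In each of these tuples the numerators of the last $n$ entries form a system of parameters of $K[\zeta]$, so all of them are systems of rank $\Pi$. We have $\ini(\sigma)=\sigma^{(e)}$, and the lowest part of $\tilde\sigma^{(i)}$ in $\zeta_i$ is $\sigma^{(i-1)}$. By Lemma \ref{lem:initial},
\[
\Phi(v_K,\sigma)\le\Phi(v_\zeta,\sigma^{(e)}),\qquad\Phi(v_\zeta,\tilde\sigma^{(i)})\le\Phi(v_\zeta,\sigma^{(i-1)}).
\]
Also $\Phi(v_\zeta,\sigma^{(0)})=0$, as a monomial basis shows.

It remains to compare $\sigma^{(i)}$ with $\tilde\sigma^{(i)}$. Let $P_0$ be the characteristic polynomial of $\zeta_i^{l_i}$ on $K[\zeta_1,\dots,\zeta_i]$, viewed as a free module of rank $\nu=l_1\cdots l_i$ over $K[g_1^{(i)},\dots,g_i^{(i)}]$. The coefficient of $Y^{\nu-a}$ has degree $al_i$ in $\zeta$. Since $l_j\le l_i$ for $j\le i$, each of its monomials is a product of at least $a$ of the $g_j^{(i)}$. Hence $P(Y)=x_0^{-\nu}P_0(x_0Y)$ has coefficients in $K[\sigma^{(i)}]$.

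The field $K(\sigma^{(i)})$ is purely transcendental over $K(g_1^{(i)},\dots,g_i^{(i)})$, so $P$ is a power of the minimal polynomial of $\zeta_i^{l_i}/x_0$. By \eqref{eq:restrict} and \eqref{eq:poisson}, the coefficient $\gamma$ in Lemma \ref{lem:exchange} has valuation $l_i\nu(\varrho_{i-1}-\varrho_i)$. Therefore
\[
\Phi(v_\zeta,\sigma^{(i)})=\Phi(v_\zeta,\tilde\sigma^{(i)})+\frac{l_i}{l_i-1}(\varrho_i-\varrho_{i-1}).
\]
Adding up and using \eqref{eq:step1} and \eqref{eq:step2}, we obtain
\[
mS(v)-A(v)\le\sum_{i=1}^e\frac{l_i}{l_i-1}(\varrho_i-\varrho_{i-1})-\varrho_e=\sum_{i=1}^e\frac{\varrho_i-\varrho_{i-1}}{l_i-1}.
\]
Since $\frac1{l-1}=\sum_{k\ge l}\frac1{k(k-1)}$, the last sum is $\sum_{k\ge2}\frac{\varrho_{e_k}}{k(k-1)}$.
\end{proof}

\section{General linear sections}\label{sec:sections}

We now apply Theorem \ref{thm:chow} to a general linear section of $X$. Such a section is again a smooth complete intersection, with the same $c$, $e$ and $D$.

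\begin{prop}\label{prop:section}
For every $0<\varepsilon<\frac12$ there is a constant $C_1$ with the following property. Assume that $2e\le(1-2\varepsilon)m$, and let $Y\subseteq X$ be a general linear section of codimension $z$, where $C_1c\le z\le\varepsilon m/4$. Then every valuation $w$ on $Y$ and every $\lambda>0$ satisfy
\[
(m-z)S(w)\le\Big(1+\frac{e}{100m}\Big)A(w)+C_1c\Big(\lambda+\frac{M_\lambda(w)}{z}\Big).
\]
\end{prop}

The proof bounds $\rho_k$ in one way for small $k$ and in another for large $k$. Both bounds use the following notion.

\begin{defn}
A point $x$ of $X$ is \emph{$(k,q)$-regular} if, for every linear subspace $L\subseteq\cT_x$ of codimension $q$, the form $\Ch_k(x;\cdot)$ is not identically zero on $L^{e_k}$.
\end{defn}

We detect regularity by the singularities of the Taylor terms. For $l\ge2$ and a nonzero vector $\kappa=(\kappa_i)_{d_i\ge l}$, put $G_{l,\kappa}=\sum\kappa_ig_{i,l}$. For $0\ne x\in\hX$ let
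\[
\beta_X(x)=\max_{l,\kappa}\ \dim\{\xi\in\bC^N\mid\nabla_\xi G_{l,\kappa}(x,\xi)=0\}.
\]
Let $\Sigma\subseteq\hX\times\bC^N$ be the set of pairs $(x,\xi)$ at which some $\nabla_\xi G_{l,\kappa}$ vanishes.

\begin{lem}\label{lem:birch}
The following hold.
\begin{enumerate}
\item We have $\dim\Sigma\le N+c-1$.
\item If $\beta_X(x)\le m-2q-2e_k-c$, then $x$ is $(k,q)$-regular.
\item The points of $\hX\setminus\{0\}$ that are not $(k,q)$-regular form a set of dimension less than $2q+2e_k+3c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $l$ and $\kappa$, and let $d$ be the largest $d_i$ with $\kappa_i\ne0$. Replacing equations by their parts of top degree does not lower the dimension of their zero locus. So the zero locus of $\nabla_\xi G_{l,\kappa}$ in $\hX\times\bC^N$ has dimension at most that of the cone defined by $\sum_{d_i=d}\kappa_i\nabla_\xi g_{i,l}=0$. On the diagonal $\xi=x$, this vector is $\binom{d-1}{l-1}\sum_{d_i=d}\kappa_i\nabla f_i(x)$. As $X$ is smooth, the cone meets the diagonal only at the origin. The diagonal has codimension $N$ in $\bC^{2N}$, so the cone has dimension at most $N$. Letting $[\kappa]$ vary adds at most $c-1$.

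(2) The hypothesis implies $q+e_k\le n$. If $x$ is not $(k,q)$-regular, there is a subspace $L\subseteq T_x\hX$ of dimension $m-q$ on which the $e_k$ forms $g_{i,l}(x,\cdot)$ have a zero component of dimension greater than $m-q-e_k$. At each point $\xi$ of this component, their differentials on $L$ are dependent. That is,
\[
\sum\kappa_{i,l}\nabla_\xi g_{i,l}(x,\xi)=\omega
\]
for some $(\kappa_{i,l})\ne0$ and some $\omega\in L^\perp$. Up to scaling, these data depend on $e_k-1+c+q$ parameters. For each choice, the parts of top degree in $\xi$ show that the solution set has dimension at most $\beta_X(x)$. Hence $\beta_X(x)>m-2q-2e_k-c$.

(3) By (2), the fiber of $\Sigma$ over such a point has dimension greater than $m-2q-2e_k-c$. Now use (1).
\end{proof}

On a general linear section the exceptional set disappears, provided that $k$ is small.

\begin{lem}\label{lem:general}
Let $Y$ be a general linear section of $X$ of codimension $z<m/3$. If $z\ge2q+2e_k+3c$, then every point of $Y$ is $(k,q)$-regular.
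\end{lem}

\begin{proof}
Write $\hY=\hX\cap\Lambda$ and $N'=\dim\Lambda=N-z$. By Lemma \ref{lem:birch}(2) applied to $Y$, it suffices to show that $\beta_Y(x)\le N'-z+c$ for all $0\ne x\in\hY$. Suppose not. Then for some $G=G_{l,\kappa}(x,\cdot)$ there is an irreducible cone $V\subseteq\Lambda$ with $\dim V>N'-z+c$ and $\nabla G(V)\subseteq\Lambda^\perp$. Note that $\dim V\ge3$.

Assume first that $\nabla G(V)$ lies in a line. Then $\nabla G$ vanishes on a subcone of dimension at least $N'-z+c$. But it takes $2z$ conditions for $\Lambda$ to contain two independent vectors. So for general $\Lambda$, Lemma \ref{lem:birch}(1) shows that the independent pairs in $\Sigma\cap(\Lambda\times\Lambda)$ form a set of dimension at most $N+c-1-2z=N'-z+c-1$. This is a contradiction.

Otherwise, for general $\xi_1,\xi_2\in V$, the vectors $x,\xi_1,\xi_2$ are independent, and so are the covectors $\nabla G(\xi_1),\nabla G(\xi_2)$. All tuples $(x,[\kappa],\xi_1,\xi_2)$ with these two independence properties depend on at most $m+c-1+2N=3N-1$ parameters. For each tuple, the subspaces $\Lambda$ that contain the three vectors and are annihilated by the two covectors form either the empty set or a set of codimension
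\[
N'z-(N'-3)(z-2)=2N'+3z-6
\]
in the Grassmannian. So for general $\Lambda$ these tuples form a set of dimension at most $N'+5$. Thus $2(N'-z+c+1)\le2\dim V\le N'+5$, that is, $m-3z+3c\le3$. This contradicts $z<m/3$.
\end{proof}

Here are the two bounds for $\rho_k$. The first avoids the $q$ largest weights altogether.

\begin{lem}\label{lem:head}
If every point of $X$ is $(k,q)$-regular, then $\rho_k(v)\le e_k\,a_{q+1}(v)$.
\end{lem}

\begin{proof}
Choose a basis $t_1,\dots,t_n$ of $T_0$ such that the $\pi^{a_i}t_i$ span $T_v$, and let $L$ be spanned by $t_{q+1},\dots,t_n$. Failure of regularity is a closed condition, so regularity also holds over the residue field of $\cO$. Hence $\Ch_k(p;\xi_1,\dots,\xi_{e_k})$ is a unit for some $\xi_a\in L$. The vectors $\pi^{a_{q+1}}\xi_a$ lie in $T_v$, and $\Ch_k$ has degree $\Pi_k$ in each of them.
\end{proof}

The second bound is cruder, but it allows an exceptional set.

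\begin{lem}\label{lem:tail}
Let $q\ge1$ satisfy $3q+2e+3c\le m$. Then for all $k\ge2$,
\[
\rho_k(v)\le\frac eq\,A(v)+\frac eq\Big(\log k+\frac{2m}q\Big)\,mS(v).
\]
\end{lem}

\begin{proof}
Let $x$ be a $(k,q)$-regular point. Choose a section $\omega$ of $\cT^*(1)^{\oplus n}$ whose components form a basis at $x$, and consider
\[
\Xi=\Ch_k^{\otimes q}\otimes\omega^{\otimes\Pi_ke_k(n-q)}.
\]
This is a twisted covariant tensor of order $\Pi_ke_kn$, with values in a fixed vector space.

We claim that $\Xi(x)$ is semistable for $\mathrm{SL}(\cT_x)$. Give a basis $t_1,\dots,t_n$ of $\cT_x$ weights $w_1\ge\dots\ge w_n=0$. By the Hilbert--Mumford criterion, we must find a nonzero component of $\Xi(x)$ of total weight at most $\Pi_ke_k\sum w_i$. The form $\Ch_k$ is nonzero on the span of $t_{q+1},\dots,t_n$, and $\omega(t_n)\ne0$. This gives a component of weight at most $q\,\Pi_ke_kw_{q+1}$, which proves the claim.

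So some homogeneous $\mathrm{SL}_n$-invariant of degree $\nu>0$ does not vanish on $\Xi(x)$. Applied to $\Xi$, it gives a section $s$ of
\[
(\det\cT^*)^{\nu\Pi_ke_k}\otimes\cO_X\big(\nu\Pi_k(qb_k+e_k(n-q))\big)
\]
with $s(x)\ne0$. Since $\det\cT^*=\cO_X(e-1)$, we may regard $s$ as a form of positive degree at most $\nu\Pi_ke(q\log k+2m)$.

In a basis of $T_v$, every component of $\Xi$ has valuation at least $q\,\Pi_k\rho_k(v)$. The change from a basis of $T_0$ to this basis has determinant of valuation $A(v)$. Therefore
\[
v(s)\ge\nu\Pi_k\big(q\rho_k(v)-e_kA(v)\big).
\]
As $x$ varies, Lemma \ref{lem:birch}(3) shows that these forms $s$ have a common zero locus of dimension less than $m-q$ in $\hX$. It follows that
\[
q\rho_k(v)-eA(v)\le e(q\log k+2m)\,\mu_{m-q}(v).
\]
Finally, $q\,\mu_{m-q}(v)\le mS(v)$ by Lemma \ref{lem:minima}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:section}]
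Put $m'=m-z$. We may assume that $A(w)\le m'S(w)$, and we take $C_1\ge10$. Then $c\le\varepsilon m/40$ and $m'-2e\ge\frac74\varepsilon m$. So $Y$ is Fano, and Lemma \ref{lem:tail} applies to $Y$ with $q=\lceil\varepsilon m/4\rceil$. It gives
\[
\rho_k(w)\le\frac{4e}{\varepsilon m}\Big(1+\log k+\frac8\varepsilon\Big)\,m'S(w).
\]
Hence there is an integer $k_0\ge2$, depending only on $\varepsilon$, such that
\[
\sum_{k>k_0}\frac{\rho_k(w)}{k(k-1)}\le\frac e{200m}\,m'S(w).
\]

Now take $C_1\ge4k_0+6$ and $q=\lfloor z/4\rfloor$. For $k\le k_0$ we have $2e_k+3c\le(2k_0+3)c\le z/2$. By Lemmas \ref{lem:general} and \ref{lem:head},
\[
\rho_k(w)\le e_k\,a_{q+1}(w)\le(k-1)c\Big(2\lambda+\frac{4M_\lambda(w)}z\Big).
\]
Theorem \ref{thm:chow} therefore yields
\[
\Big(1-\frac e{200m}\Big)m'S(w)\le A(w)+4c\log k_0\Big(\lambda+\frac{M_\lambda(w)}z\Big).
\]
The proposition follows once we also take $C_1\ge8\log k_0$.
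\end{proof}

\section{Complete intersections}\label{sec:ci}

In our notation, Theorem \ref{main-2} reads as follows.

\begin{thm}\label{thm:ci}
For every $0<\varepsilon<\frac12$ there is a constant $C$ such that, if $2e\le(1-2\varepsilon)m$ and $e\ge Cc\log(m/e)$, then
\[
\delta(H)\ge r+\frac{e^2}{100m}.
\]
\end{thm}

To use Proposition \ref{prop:section}, we must move a valuation from $X$ to a general linear section $Y$, although $Y$ may miss its center. We do this by degenerating $\hX$ to $\hY\times\bA^z$. In the next lemma, $\nu$ is the smallest value of the limiting valuation on the linear forms of $Y$, and $b$ is the sum of its values on the coordinates of $\bA^z$.

\begin{lem}\label{lem:degenerate}
Let $v$ be a nontrivial valuation on $X$, and write $\mu_j=\mu_j(v)$. Let $0<z\le\min\{r-1,n-2\}$ and $\iota>0$. For a general linear section $Y$ of codimension $z$, there are a valuation $w$ on $Y$ and real numbers $\nu,b$ such that
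\begin{enumerate}
\item $\nu+\mu_j(w)\ge\mu_{z+j}-\iota$ for $1\le j\le m-z$;
\item $b\ge\mu_1+\dots+\mu_z-\iota$;
\item $b+(m-z)(\nu+S(w))\ge mS(v)-\iota$;
\item $b+(r-z)\nu+A(w)+2m(\nu-\mu_{z+1})\le A(v)+\iota$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $v=\ord_E$. Take $s_1,\dots,s_m$ from Lemma \ref{lem:minima}, with error $\iota'=\iota/(2m)$. Let $Y$ be cut out by general linear forms $x_1,\dots,x_z$, and let $R'$ be its coordinate ring. Then $x_1,\dots,x_{j-1},s_j,\dots,s_m$ is a system of parameters of $R$ for each $j\le z+1$.

Pass to the associated graded ring for the $x_1$-adic filtration, then for the $x_2$-adic filtration, and so on. In $z$ steps this degenerates $R$ to $R'[x_1,\dots,x_z]$. In this proof, $\ini$ denotes the resulting initial forms and initial ideals. Fix a sufficiently large and divisible degree $t$. Let $k>0$ be divisible by all the positive values of $v$ on $R_t$. Let $\fa\subseteq R$ be generated by the forms with $v\ge k$, and put
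\[
\fb=\ini(\fa),\qquad\theta=\frac{A(v)+2m\mu_{z+1}+\iota}k .
\]

\emph{Construction of the valuation.} Each step of the degeneration is a flat family over $\bA^1$, trivial away from the origin, whose total space and fibers are normal complete intersections. By the restriction theorem for a normal Cartier divisor \cite[Theorem 9.5.13]{Laz}, the multiplier ideal on the central fiber is contained in the restriction of the multiplier ideal on the total space. Applying this $z$ times gives
\[
\cJ(\fb^\theta)\subseteq\ini\,\cJ(\fa^\theta).
\]
The valuation induced by $v$ on $\hX$ has log discrepancy $A(v)$. So every form $s\in\cJ(\fa^\theta)$ has $v(s)>2m\mu_{z+1}+\iota$.

Let $\fq\subseteq R'[x_1,\dots,x_z]$ be generated by $R'_{2m}$. If $\fq\subseteq\cJ(\fb^\theta)$, then the forms of degree $2m$ in $\cJ(\fa^\theta)$ restrict onto $R'_{2m}$. Their zero locus then meets $\hY$ only at the vertex, so it has dimension at most $z$. This contradicts the definition of $\mu_{z+1}$.

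Hence $\fq\not\subseteq\cJ(\fb^\theta)$. On an equivariant log resolution we find a $\mathbb G_m^{z+1}$-invariant divisorial valuation $u$ on $\hY\times\bA^z$ with
\[
A(u)+u(\fq)\le\theta\,u(\fb).
\]
Since $Y$ is Fano of index $r-z$, the variety $\hY\times\bA^z$ is klt. So $u(\fb)>0$, and we rescale to have $u(\fb)=k$. By invariance,
\[
u(s\,x_1^{\alpha_1}\cdots x_z^{\alpha_z})=w(s)+\nu\deg s+\sum\alpha_jb_j
\]
for forms $s\in R'$. Here $\nu,b_j\ge0$, and the restriction $w$ of $u$ to $\bC(Y)$ is divisorial or trivial \cite[Lemma 4.1]{BHJ}. With $b=\sum b_j$ we have
\[
A(u)=A(w)+(r-z)\nu+b,\qquad u(\fq)=2m\nu.
\]
This proves (4).

\emph{The other inequalities.} If $s\in R_t$ and $v(s)>0$, then $s^{k/v(s)}\in\fa$. Consequently
\begin{equation}\label{eq:dominate}
u(\ini(s))\ge v(s)\qquad\text{for all }s\in R_t.
\end{equation}
The forms $s_{z+1},\dots,s_m$ restrict to a system of parameters of $R'$. Applying \eqref{eq:dominate} to their powers gives $w(s_j|_Y)\ge(\mu_j-\iota'-\nu)\deg s_j$ for $j>z$. This implies (1).

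For $j\le z$, the ring $R/(x_1,\dots,x_{j-1})$ is finite over $\bC[s_j,\dots,s_m]$. So $x_j^t$ is congruent modulo $(x_1,\dots,x_{j-1})$ to a form $s$ with $v(s)\ge(\mu_j-\iota')t-O(1)$, where the constant does not depend on $t$. Since $\ini(s)=x_j^t$, we get $b_j\ge\mu_j-2\iota'$ for large $t$. This gives (2).

Finally, $R_t$ has a basis that is compatible with $v$ and has linearly independent initial forms, because any two filtrations have a common compatible basis. By \eqref{eq:dominate}, the filtration of $R'[x_1,\dots,x_z]$ defined by $u$ satisfies $S_t(u)\ge S_t(v)$. In large degree, each $x_j$ accounts on average for a fraction $1/m$ of the degree. Hence
\[
mS(u)=b+(m-z)(\nu+S(w)).
\]
For large $t$, (3) now follows from \cite[Corollary 2.10]{BJ}, whose bound on $t$ does not depend on $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
Let $C_1$ be as in Proposition \ref{prop:section}, and put
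\[
\gamma=\frac{e^2}{100m},\qquad z_0=\lceil\varepsilon e/10\rceil,\qquad z_1=\lfloor\varepsilon m/4\rfloor .
\]
Since $m\ge2e$, we have $e/c\ge C\log2$. By concavity, $\log D\le c\log(1+e/c)$. So if $C$ is large in terms of $\varepsilon$, then
\[
\log D\le\frac e{100},\qquad C_1c\le z_0\le\frac e{10},\qquad z_1\ge\max\Big\{z_0,\frac{\varepsilon m}8\Big\}.
\]

Suppose that the theorem fails. Then there is a valuation $v$ with $S(v)=1$ and $A(v)<r+\gamma$. Put
\[
\lambda_j=(1-\mu_j(v))_+,\qquad B=B_1(v)=\sum_{j=1}^m\lambda_j .
\]
The $\lambda_j$ are nonincreasing and at most $1$. Corollary \ref{cor:bezout} with $\lambda=1$ gives $2B\ge e-\gamma-2\log D$, so
\begin{equation}\label{eq:B}
B\ge\tfrac25e,\qquad\gamma\le\frac{eB}{40m}\le B .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\lambda_{z+1}\le\frac B{10m}+\frac{24C_1c}e\cdot\frac Bz\qquad\text{for }z_0\le z\le z_1 .
\end{equation}

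To prove the claim, we may assume that $\lambda:=\lambda_{z+1}>0$, so that $\mu_{z+1}(v)=1-\lambda$. Take $Y,w,\nu,b$ from Lemma \ref{lem:degenerate}, with $Y$ general enough for Proposition \ref{prop:section}. Each inequality below holds up to an error $O(\iota)$ whose constant is independent of $Y$ and $w$. We omit these errors, as \eqref{eq:claim} involves only $v$ and we may let $\iota\to0$ at the end.

Write $m'=m-z$ and $\nu=1-\lambda+h$. Since $\mu_1(w)=0$, part (1) of Lemma \ref{lem:degenerate} gives $h\ge0$, and also
\[
B_\lambda(w)\le\sum_{j>z}(1+h-\mu_j(v))_+\le B+m'h .
\]
Part (2) gives $b\ge z-B$, so part (4) implies
\begin{equation}\label{eq:A}
A(w)\le\gamma+B+(r-z)\lambda-2mh\le2B+m\lambda .
\end{equation}
Subtracting (4) from (3), we find
\begin{equation}\label{eq:excess}
m'S(w)-A(w)\ge e-\gamma-e\nu+2mh\ge e\lambda-\gamma .
\end{equation}
Corollary \ref{cor:bezout} on $Y$, together with the first inequality in \eqref{eq:A}, gives
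\begin{align*}
\tfrac13M_\lambda(w)&\le2(B+m'h)+2\lambda\log D-m'\lambda+A(w)\\
&\le3B+\gamma+(2\log D-e)\lambda\le4B .
\end{align*}
Inserting this bound, \eqref{eq:A} and \eqref{eq:excess} into Proposition \ref{prop:section}, we get
\[
e\lambda-\gamma\le\frac e{100m}(2B+m\lambda)+C_1c\Big(\lambda+\frac{12B}z\Big).
\]
Since $C_1c\le e/10$, it follows from \eqref{eq:B} that
\[
\frac{e\lambda}2\le\frac{eB}{20m}+\frac{12C_1cB}z .
\]
This is \eqref{eq:claim}.

Now add up the $\lambda_j$. We use $\lambda_j\le1$ for $j\le z_0$, the claim for $z_0<j\le z_1+1$, and $\lambda_j\le\lambda_{z_1+1}$ for larger $j$. This gives
\[
B\le z_0+\frac B{10}+\frac{24C_1c}e\,B\Big(\sum_{z=z_0}^{z_1}\frac1z+\frac m{z_1}\Big).
\]
By \eqref{eq:B} we have $z_0\le B/4$. The expression in parentheses is at most $1+\log\frac{5m}{2e}+\frac8\varepsilon$. As $m\ge2e$, this is at most $C_2\log(m/e)$ for a constant $C_2$ depending only on $\varepsilon$. If $C\ge48C_1C_2$, we obtain
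\[
B\le\frac B4+\frac B{10}+\frac B2,
\]
which is impossible because $B>0$.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $X$ be the Fermat hypersurface of degree $d=e+1$. In suitable coordinates its equation is $x_0^{d-1}y+x_1^d+\dots+x_n^d$ modulo $y^2$. Let $v$ be the order of vanishing at $[1:0:\dots:0]$. The associated graded ring of $v$ is defined by this polynomial, with weights $0,1,\dots,1,d$ on $x_0,x_1,\dots,x_n,y$. Hence $mS(v)=n+e$, and
\[
\delta(H)\le\frac{mn}{n+e}=r+\frac{e(e-1)}{n+e}.
\]
So the term $e^2/m$ in Theorem \ref{thm:ci} has the correct order of magnitude.
\end{rem}

\begin{thebibliography}{dFEM04}

\bibitem[AZ22]{AZ22} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

\bibitem[AZ23]{AZ23} H.~Abban and Z.~Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023); arXiv:2101.09246.

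\bibitem[AGP06]{AGP} C.~Arezzo, A.~Ghigi and G.~P.~Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. Reine Angew. Math. \textbf{591} (2006).

\bibitem[BR21]{BR} R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. \textbf{170} (2021).

\bibitem[Bir62]{Bir} B.~J.~Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962).

\bibitem[BJ20]{BJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[BHJ17]{BHJ} S.~Boucksom, T.~Hisamoto and M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem[CDG26]{CDG} L.~Campo, K.~DeVleming and T.~Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

\bibitem[CDS15]{CDS} X.~Chen, S.~Donaldson and S.~Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. \textbf{28} (2015).

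\bibitem[dFEM04]{dFEM} T.~de Fernex, L.~Ein and M.~Musta\c t\u a, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem[DP14]{DP} J.-P.~Demailly and H.~H.~Pham, \emph{A sharp lower bound for the log canonical threshold}, Acta Math. \textbf{212} (2014).

\bibitem[DR07]{DR} L.~DeMarco and R.~Rumely, \emph{Transfinite diameter and the resultant}, J. Reine Angew. Math. \textbf{611} (2007).

\bibitem[Fuj19]{Fuj} K.~Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem[FO18]{FO} K.~Fujita and Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem[Hu26]{Hu} Y.~Hu, \emph{K-stability of a class of smooth Fano complete intersections}, arXiv:2610.03311.

\bibitem[Jou91]{Jou} J.-P.~Jouanolou, \emph{Le formalisme du r\'esultant}, Adv. Math. \textbf{90} (1991).

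\bibitem[Kol96]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LX26]{LX} K.~Liu and H.~Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[Puk98]{Puk} A.~V.~Pukhlikov, \emph{Birational automorphisms of Fano hypersurfaces}, Invent. Math. \textbf{134} (1998).

\bibitem[Tia15]{Tian} G.~Tian, \emph{K-stability and K\"ahler--Einstein metrics}, Comm. Pure Appl. Math. \textbf{68} (2015).

\bibitem[XZ26]{XZ} C.~Xu and Z.~Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\bibitem[Zha95]{Zha} S.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[Zhu20]{Zhu} Z.~Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index $1$}, Duke Math. J. \textbf{169} (2020).

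\end{thebibliography}

\end{document}
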